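\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{examples}[theorem]{Examples}
\newtheorem*{assumR}{Assumption [R]}
\newtheorem*{assumG}{Assumption [G]}
\newcommand{\eps}{\varepsilon}
\newcommand{\eqd}{\stackrel{\mathcal D}{=}}
\newcommand{\cR}{\mathcal R}
\newcommand{\bp}{\mathbf p}

\begin{document}

\title{The Brunet--Derrida law for stochastic recursions\\ on directed random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a fixed random $d$-regular directed graph with $n$ vertices, consider the Markov chain in which each vertex takes the sum, or the maximum, of the values of its inbound neighbors multiplied by independent random weights. Let $\gamma$ be the exponential growth rate of this recursion on the limiting tree. We show that in the frozen regime the growth rate on the graph is
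$$\gamma-\frac{\chi}{(\log n+3\log\log n)^2}+O\big((\log n)^{-3}\big),$$
with an explicit constant $\chi$. This is the expansion conjectured by Brunet, Derrida, Mueller and Munier for noisy traveling waves. The proof also establishes it for the original particle model of Brunet and Derrida and for the branching random walk with selection. As a consequence we locate the stability threshold of the chain. We then prove that its stationary distribution converges to the endogenous solution of the branching fixed-point equation up to a distance of nearly $(\log n)^{-3}$ from the threshold, and that for sums this convergence fails within a distance of order $(\log n)^{-3}$.
\end{abstract}

\section{Introduction}

The stationary marginals of a Markov chain on a large, locally tree-like directed graph are expected to nearly solve a branching distributional fixed-point equation. Fraiman, Lin and Olvera-Cravioto \cite{FLO} proved this for recursions that are contractions both on the graph and on the limiting tree; see \cite{FLO2} for opinion dynamics, and \cite{LRW} for general results on bounded time intervals. The aim of this paper is to find how far the principle extends for the two most studied equations,
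\begin{equation}\label{eq:two}
\cR\eqd\zeta+\sum_{j=1}^d\xi_j\cR_j\qquad\text{and}\qquad\cR\eqd\zeta\vee\max_{1\le j\le d}\xi_j\cR_j .
\end{equation}
The first is the smoothing transform \cite{AB,AM}. The logarithm of the second is the high-order Lindley equation of queueing theory \cite{KKS,OR}.

The corresponding chains are unbounded and need not have a stationary distribution. Whether they do is decided by the sign of a growth rate $\gamma_n$, which is the top Lyapunov exponent of a product of sparse random matrices in the first case and a last passage constant in the second. Contraction gives only an upper bound for $\gamma_n$. The analogous rate $\gamma$ on the tree is explicit \cite{Big76,DS}, but $\gamma_n$ is defined by letting time tend to infinity on a fixed graph, far beyond the scale on which the graph looks like a tree.

The difference $\gamma-\gamma_n$ has a long history in statistical physics, where the graph is usually redrawn at every step. Cook and Derrida \cite{CD} predicted that it tends to zero. Brunet and Derrida \cite{BD} predicted that it is asymptotic to $\chi/\log^2n$, with an explicit $\chi$, and that this is a universal feature of fronts made of $n$ particles. Brunet, Derrida, Mueller and Munier \cite{BDMM1,BDMM2} refined the prediction to
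\begin{equation}\label{eq:conj}
\gamma_n=\gamma-\frac{\chi}{\log^2n}+(6+o(1))\,\frac{\chi\log\log n}{\log^3n}.
\end{equation}

The first correction in \eqref{eq:conj} was proved by B\'erard and Gou\'er\'e \cite{BG} for the branching random walk with selection. Mueller, Mytnik and Quastel \cite{MMQ} proved it for the noisy KPP equation, with an error of the same order as the second correction. The length $\log n+3\log\log n$ appears in the work of Berestycki, Berestycki and Schweinsberg \cite{BBS} on branching Brownian motion with absorption. Maillard \cite{Mai} identified both corrections for branching Brownian motion with selection, over times of order $\log^3n$ and from suitable initial configurations. Certain special models can be solved exactly \cite{BDMM2,CQR}. To our knowledge, the second correction has not been proved for the asymptotic speed of the branching random walk with selection, and neither correction has been proved for sparse matrix products or on a fixed random graph.

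We prove \eqref{eq:conj}, with error $O(\log^{-3}n)$, for all of these models. We then use the same estimates to determine when the stationary distribution converges to the endogenous solution of \eqref{eq:two}.

The upper bound comes from a new fixed-point equation, obtained by capping the linear equation in \eqref{eq:two}. Attaching independent copies of its solution to the vertices gives a one-step inequality in which the graph enters only through its number of vertices. This extends the comparison of polymers with trees by Jensen's inequality \cite{CV}, and plays the role that survival probabilities play in \cite{BG}. The lower bound is a renewal argument on the time scale $\log^3n$, in which a branching random walk in a strip is run on the graph and charged for its collisions. The strip, the sine weights and the complex characteristic roots are taken from \cite{BD,BBS,BG2}.

Section~\ref{S.Structure} describes the recursions and Section~\ref{S.Main} states the results. Section~\ref{S.Sol} introduces the fixed-point equations that we use, and Section~\ref{S.Proofs} contains the proofs. The appendix verifies our assumption on the graph for random regular digraphs.

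\subsection{Structure of the recursions}\label{S.Structure}

Fix $d\ge2$. Let $G_n$ be a directed graph on $V_n=\{1,\dots,n\}$ in which every vertex has $d$ inbound and $d$ outbound edges. Loops and multiple edges are allowed. Let $\oplus$ denote either addition (the \emph{linear case}) or maximum. We study the chain on $[0,\infty)^n$ given by
\begin{equation}\label{eq:rec}
R_i^{(k+1)}=\zeta_i^{(k)}\oplus\bigoplus_{j\to i}\xi_{j,i}^{(k)}R_j^{(k)},\qquad i\in V_n,\quad k\ge0 .
\end{equation}
The edge noises, one for each edge and time, are i.i.d.\ copies of a random variable $\xi>0$. The vertex noises are independent of them and are i.i.d.\ copies of a variable $\zeta$ with values in a compact subset of $(0,\infty)$. Define
$$\psi(s)=\log\big(d\,E[\xi^s]\big).$$

\begin{assumR}
There is $\theta>0$ such that $\psi$ is finite on a neighborhood of $[0,\theta]$ and $\theta\psi'(\theta)=\psi(\theta)$. In the linear case, $\theta<1$.
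\end{assumR}

The weights may be lattice. The condition $\theta<1$ defines the frozen regime of \cite{DS}. When it fails, the threshold on the tree is $dE[\xi]=1$, which a first moment argument already reaches. We set
$$\gamma=\frac{\psi(\theta)}{\theta}=\min_{s>0}\frac{\psi(s)}{s},\qquad\chi=\frac{\pi^2\theta\psi''(\theta)}2,\qquad\ell=\log n+3\log\log n .$$

To define the growth rate, run \eqref{eq:rec} without the vertex noises from $\mathbf R^{(0)}=(1,\dots,1)$, and let
$$\gamma_n=\lim_{k\to\infty}\frac1k\log\max_iR_i^{(k)}.$$
By Kingman's theorem the limit exists almost surely and in $L^1$, and it is deterministic once $G_n$ is given. If $\gamma_n<0$, backward iteration shows that \eqref{eq:rec} converges in distribution from every initial state to a unique stationary law. If $\gamma_n>0$, the chain tends to infinity.

\begin{examples}\label{Ex}
The following variants will be covered by the same proof.
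\begin{enumerate}
\item \emph{Redrawn graph.} At every step each vertex chooses its $d$ inbound neighbors independently and uniformly. With maxima this is the particle model of \cite{BD}, and with sums it is a matrix product of the type studied in \cite{CD}.
\item \emph{Branching random walk with selection} \cite{BDMM2,BG}. Each of $n$ particles on $\mathbb R$ is replaced by $d$ children, displaced by independent copies of $\log\xi$, and the $n$ rightmost children are kept. Here $\gamma_n$ is the asymptotic speed, and any $\theta>0$ is allowed.
\item \emph{Complex weights.} In the linear recursion on $G_n$, each weight is multiplied by an independent uniform phase. Here $\gamma_n$ is the top Lyapunov exponent, and the condition $\theta<1$ is relaxed to $\theta<2$.
\end{enumerate}
\end{examples}

\section{Characterizing the growth rate and the typical behavior}\label{S.Main}

A \emph{path} from a vertex $v$ is a sequence of edges that starts at $v$ and traverses each edge against its direction. There are $d^t$ paths of length $t$ from $v$. Let $Q$ be the transition matrix of a uniformly chosen path; it is doubly stochastic. Consider two paths from $v$, chosen uniformly subject to having different first edges. Let $q_v(s)$ be the probability that $s$ is the first positive time at which they are at the same vertex.

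\begin{assumG}
There is a constant $C_G$ such that, with $\tau=\lfloor\log^{3/2}n\rfloor$,
$$\max_{v,w}Q^\tau(v,w)\le\frac{C_G}n\qquad\text{and}\qquad\max_{1\le s\le\tau}\frac1n\sum_{v}q_v(s)\le\frac{(\log n)^{C_G}}n .$$
\end{assumG}

This is a deterministic condition. It holds with probability tending to one for the regular directed configuration model with $d\ge3$, and for the union of $d\ge2$ independent uniform permutations; see the appendix. From now on the graph is fixed, and probabilities refer to the noises and to uniformly chosen vertices.

\begin{theorem}\label{T.Main}
Under Assumptions \textup{[R]} and \textup{[G]}, for all large $n$,
\begin{equation}\label{eq:main}
\left|\gamma_n-\gamma+\frac{\chi}{(\log n+3\log\log n)^2}\right|\le\frac{C}{\log^3n},
\end{equation}
where $C$ depends only on $d$, $C_G$ and the law of $\xi$.
\end{theorem}

Expanding the square gives \eqref{eq:conj}. The upper bound on $\gamma_n$ does not use Assumption [G], so random graphs have the largest possible growth rate up to the error term.

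\begin{cor}\label{C.Models}
The estimate \eqref{eq:main} holds for each of the three models in Examples~\ref{Ex}.
\end{cor}

We now turn to the stationary distribution. Scale $\xi$ so that $\gamma=0$, and use the weights $e^{\delta}\xi$, where $\delta\in\mathbb R$ measures the load. The fixed-point equation has a finite nonnegative solution exactly when $\delta\le0$, and we write $\cR^*_\delta$ for its minimal solution, which is endogenous (see Section~\ref{S.Sol}). On the graph the critical load is
$$\delta_n^*=-\gamma_n=\chi\ell^{-2}+O(\ell^{-3})>0 .$$
Thus there is a range of loads in which the chain is stable although the equation has no solution.

\begin{theorem}\label{T.Stat}
Suppose that Assumptions \textup{[R]} and \textup{[G]} hold and that $\gamma=0$. Let $\mathbf R$ have the stationary law of \eqref{eq:rec} with weights $e^{\delta_n}\xi$, where $\delta_n<\delta_n^*$. Let $I,I_1,I_2,\dots$ be independent uniform vertices.
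\begin{enumerate}
\item[A)] If $\delta_n\to\delta\in(-\infty,0]$ and
$$\frac{(\delta_n^*-\delta_n)\log^3n}{\log\log\log n}\to\infty,$$
then for every $m$ the vector $(R_{I_1},\dots,R_{I_m})$ converges in distribution to $m$ independent copies of $\cR^*_\delta$.
\item[B)] In the linear case, if $(\delta_n^*-\delta_n)\log^3n$ is bounded, then no subsequence of $R_I$ converges in distribution to $\cR_0^*$.
\end{enumerate}
\end{theorem}

\begin{remark}
For a load that does not depend on $n$, Part (A) says that the limits $k\to\infty$ and $n\to\infty$ commute whenever the equation has a solution, including the boundary case $\delta=0$. The contraction condition of \cite{FLO} requires $de^\delta E[\xi]<1$ in the linear case, which is strictly stronger. We do not know whether the factor $\log\log\log n$ between (A) and (B) can be removed. Unlike \cite{FLO}, we do not treat graphs with unequal degrees.
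\end{remark}

\section{Solutions to branching recursions}\label{S.Sol}

Attach independent copies of $\xi$ to the edges of the rooted $d$-ary tree, and independent copies of $\zeta$ to its nodes. Let $\Pi_{\mathbf i}$ be the product of the edge weights between the root and the node $\mathbf i$, and let $|\mathbf i|$ be its depth. Iterating \eqref{eq:two} from zero with weights $e^\delta\xi$ gives
$$\cR^*_\delta=\bigoplus_{\mathbf i}\zeta_{\mathbf i}\,e^{\delta|\mathbf i|}\,\Pi_{\mathbf i}.$$
This is a function of the noises, and every nonnegative solution dominates it stochastically. If $\gamma=0$, it is infinite for $\delta>0$ by \cite{Big76}. It is finite for $\delta\le0$; see \cite{BK}, or the proof of Theorem~\ref{T.Stat}.

It is convenient to normalize the weights. Put $X=\theta(\log\xi-\gamma)$, so that
$$dE[e^X]=1,\qquad dE[Xe^X]=0,\qquad\sigma^2:=dE[X^2e^X]=\theta^2\psi''(\theta)>0 .$$
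Fix $\beta'>\beta>1$ with $E[e^{\beta'X}]<\infty$, and with $\beta\theta\le1$ in the linear case. Positive constants $c,C$ may depend on these data and on $C_G$, and may change from line to line.

The function $f(z)=z^{-1}\log(dE[e^{zX}])$ is analytic near $1$, with $f(1)=f'(1)=0$ and $f''(1)=\sigma^2$. Let $L$ be large and $\omega=\pi/L$. Since $\omega^{-1}\operatorname{Im}f(a+i\omega)=f'(a)+O(\omega^2)$, there is a real $a=1+O(L^{-2})$ for which $f(a+i\omega)$ is real. Call this value $-\eps(L)$. Then
\begin{equation}\label{eq:root}
dE\big[e^{(a+i\omega)(X+\eps(L))}\big]=1,\qquad\eps(L)=\frac{\pi^2\sigma^2}{2L^2}+O(L^{-4}).
\end{equation}
Theorem~\ref{T.Main} states that $\theta(\gamma_n-\gamma)=-\eps(\ell)+O(\ell^{-3})$.

The linear equation with weights $e^{\beta(X+\eps(L))}$ has no finite solution. We make it solvable by imposing a cap $H>1$:
\begin{equation}\label{eq:cap}
W\eqd H\wedge\widetilde W,\qquad\widetilde W=1+\sum_{j=1}^de^{\beta(X_j+\eps(L))}W_j .
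\end{equation}
Here the $X_j$ and $W_j$ are independent copies of $X$ and $W$. Monotone iteration from zero gives a solution with $1\le W\le H$. The next lemma shows that the cap is rarely used.

\begin{lemma}\label{L.Cap}
There is a constant $B_0$ such that the following holds for large $L$. If $B_0\le B\le\sqrt L$, $K=L-B$ and $H=e^{\beta K}$, then
$$\rho:=E\big[\log^+(\widetilde W/H)\big]\le Ce^{-K},\qquad u(x):=E\big[1\wedge e^{\beta x}W\big]\le Ce^x\quad\text{for }x\ge-B .$$
\end{lemma}

\section{Proofs}\label{S.Proofs}

Give each edge, at each time $s\ge1$, an independent copy of $X$. For a path $\bp$ of length $|\bp|$, let $S(\bp)$ be the sum over $s$ of the variable carried by its $s$th edge at time $s$. After reversing time, the chain without vertex noises has at time $k$ the law of the vector with coordinates $\bigoplus e^{\gamma k+S(\bp)/\theta}$, where $\bp$ ranges over the paths of length $k$ from each vertex. For every family of paths,
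\begin{equation}\label{eq:norms}
\sup_{\bp}e^{S(\bp)/\theta}\le\bigoplus_{\bp}e^{S(\bp)/\theta}\le\Big(\sum_{\bp}e^{\beta S(\bp)}\Big)^{1/(\beta\theta)} .
\end{equation}
We bound the right side from above and the left side from below.

\subsection{The upper bound}

\begin{proof}[Proof of Lemma~\ref{L.Cap}]
Write $X'=X+\eps(L)$ and $\tilde u(x)=E[1\wedge e^{\beta x}\widetilde W]$. The function $u$ is increasing, and $u(x+y)\le e^{\beta y}u(x)$ for $y\ge0$. Since $r\mapsto1\wedge r$ is subadditive,
\begin{equation}\label{eq:sub}
0\le\tilde u(x)-u(x)\le e^{\beta x}+dE[u(x+X')]-u(x).
\end{equation}

We first bound $\tilde u-u$ from below. Taking means in \eqref{eq:cap} gives
$$E[(\widetilde W-H)^+]=1+\big(dE[e^{\beta X'}]-1\big)E[W]\ge cE[W],$$
because $dE[e^{\beta X}]>1$. With $p=\beta'/\beta$ we have $E[\widetilde W^p]\le CE[W^p]\le CH^{p-1}E[W]$. Hence $E[(\widetilde W-\lambda H)^+]\le C\lambda^{1-p}E[W]$ for $\lambda\ge1$. Taking $\lambda=e^{\beta A_0}$ with $A_0$ a large constant, we obtain
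\begin{equation}\label{eq:defect}
\tilde u(x)-u(x)\ge ce^{\beta x}E[W],\qquad x\le-K-A_0 .
\end{equation}

Next, for $-L\le b\le0$, define
$$g_b(x)=e^{-ax}L\sin(\omega(x-b))\,1(x\ge b),\qquad\Gamma(b)=\int u(x)\big(dE[g_b(x-X')]-g_b(x)\big)\,dx .$$
Without the indicator in $g_b$, the bracket would vanish by \eqref{eq:root}. Therefore
$$\Gamma(b)=dE\int u(x)\,e^{-a(x-X')}L\sin(\omega|x-X'-b|)\,1(b\text{ lies between }x\text{ and }x-X')\,dx .$$
The inner integral is at most $\pi X'^2e^{\beta(X')^+}e^{-ab}u(b)$ in absolute value. It is nonnegative when $|X'|\le L$, and it is at least $ce^{-ab}u(b)$ when $X'$ lies in a fixed compact subset of $(0,\infty)$. Since $e^{-ab}\asymp e^{-b}$, it follows that
\begin{equation}\label{eq:flux}
ce^{-b}u(b)\le\Gamma(b)\le Ce^{-b}u(b).
\end{equation}

Let $A\ge A_0+2$ be a constant to be chosen, and put $B_0=2A$ and $B'=B-A$. For $1\le b\le B$ set
$$\kappa=\frac{\sin(\omega b)}{\sin(\omega(B'+b))},\qquad\kappa'=\frac{\sin(\omega B')}{\sin(\omega(B'+b))}\ge\frac14,\qquad g=\kappa g_{-K-A}-\kappa'g_{-b}+g_0 .$$
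The sinusoid $\kappa\sin(\omega(x+K+A))-\kappa'\sin(\omega(x+b))+\sin(\omega x)$ vanishes at $0$ and at $-b$, so it vanishes identically. Thus $g$ is supported on $[-K-A,0]$. It equals $\kappa g_{-K-A}$ to the left of $-b$ and $e^{-ax}L\sin(\omega|x|)$ on $[-b,0]$. In particular $0\le g(x)\le C|x|e^{-x}$, and $\int g(x)e^{\beta x}dx\le C$.

Integrating \eqref{eq:sub} against $g$ gives
$$\int g\,(\tilde u-u)+\kappa'\Gamma(-b)\le C+\kappa\Gamma(-K-A)+\Gamma(0).$$
Let $J=e^{-(\beta-1)K}E[W]$. By \eqref{eq:defect}, the interval $[-K-A_0-1,-K-A_0]$ contributes at least $c\kappa J$ to the integral. By \eqref{eq:flux}, $\Gamma(0)\le C$ and $\Gamma(-K-A)\le Ce^{-(\beta-1)A}J$. None of these constants depends on $A$. For $A$ large we therefore obtain
$$\kappa J+e^bu(-b)\le C,\qquad1\le b\le B .$$
This proves the bound on $u$. For $b=B$ we have $\kappa\ge1/4$, so $J\le C$. Finally, $\rho\le E[\widetilde W]/H\le CE[W]/H\le Ce^{-K}$.
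\end{proof}

Give a path $\bp$ the weight $e^{\beta(S(\bp)+\eps(L)|\bp|)}$. For a fixed set of starting vertices, let $z_w(t)$ be the total weight of the paths of length $t$ that end at $w$, and let $y_t=\sum_wz_w(t)$. Let $\{W_w\}$ be independent copies of $W$, independent of everything else.

\begin{lemma}\label{L.Comp}
Let $F:[0,\infty)\to[0,\infty)$ be concave and nondecreasing, with $F(\lambda x)\le F(x)+\log\lambda$ for $\lambda\ge1$. Then, for $0\le k\le t$,
$$E\Big[F\Big(\sum_{s=k}^ty_s\Big)\Big]\le E\Big[F\Big(\sum_wz_w(k)W_w\Big)\Big]+(t-k)\,n\rho .$$
\end{lemma}

\begin{proof}
Let $\Phi_t=E[F(\sum_{k\le s<t}y_s+\sum_wz_w(t)W_w)]$. Since $W\ge1$, it suffices to show that $\Phi_{t+1}\le\Phi_t+n\rho$.

The weight $z_w(t+1)$ is a sum of contributions $b_e$, one for each edge $e$ by which a path can arrive at $w$. Take independent copies $W_e$ of $W$ for all edges. At each $w$ with $z_w(t+1)>0$, choose one such edge $e(w)$ with probability proportional to $b_e$. Given the weights, the variables $W_{e(w)}$ are again independent copies of $W$. The average of $z_w(t+1)W_{e(w)}$ over the choice is $\sum_eb_eW_e$. Apply Jensen's inequality to the choices, and group the edges by the vertex that the path leaves. This gives
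$$\Phi_{t+1}\le E\Big[F\Big(\sum_{k\le s<t}y_s+\sum_wz_w(t)\widetilde W_w\Big)\Big],$$
where the $\widetilde W_w$ are independent copies of $\widetilde W$. The term $y_t$ has been absorbed by the constant $1$ in \eqref{eq:cap}. Replacing each $\widetilde W_w$ by $H\wedge\widetilde W_w$ lowers $F$ by at most $\sum_w\log^+(\widetilde W_w/H)$, and turns the expectation into $\Phi_t$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{T.Main}]
Take $L=\ell$, $B=B_0$ and $F(x)=\log(1+x)$, and start from all vertices. Since $e^\ell=n\log^3n$, Lemmas~\ref{L.Cap} and~\ref{L.Comp} give
$$E[\log y_t]\le\log(1+nH)+Ct\ell^{-3}.$$
Divide by $t$, let $t\to\infty$ and use \eqref{eq:norms}. The result is $\theta(\gamma_n-\gamma)\le-\eps(\ell)+C\ell^{-3}$.
\end{proof}

\subsection{The branching random walk in a strip}

Let $L$ be a large integer and $\eps=\eps(L)$. In the \emph{strip process}, a particle at height $x$ has $d$ children at heights $x+X_j+\eps$, with independent increments. Children outside $[0,L]$ are killed.

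Let $\{Y_t\}$ be the random walk with step distribution $dE[e^X;X\in\cdot\,]$. Its steps are centered, have variance $\sigma^2$, and have some exponential moments. Starting from one particle at $y$, the mean measure of generation $t$ is $e^{y-x}p_t(y,dx)$, where
$$p_t(y,dx)=e^{\eps t}P\big(y+Y_t+\eps t\in dx,\ y+Y_s+\eps s\in[0,L]\text{ for all }s\le t\big).$$

We use the following classical facts about $Y$ and $-Y$.
\begin{itemize}
\item $\sup_xP(Y_t\in[x,x+1])\le C/\sqrt t$.
\item $P(\min_{s\le t}Y_s\ge-y)\le C(1+y)/\sqrt t$ for $y\ge0$, and this probability is at least $c/\sqrt t$ for $y=0$ \cite{Koz}. The rescaled walk conditioned to stay positive converges to the Brownian meander \cite{Bol}.
\item The mean overshoot over a level is bounded uniformly in the level. By optional stopping, $E[y+Y_t;\min_{s\le t}Y_s\ge-y]\le y+C$, and the probability of reaching $r$ before going below $-y$ is at most $C(1+y)/r$.
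\end{itemize}
Put $h(x)=1+L\sin(\pi x/L)$ and $\Delta_t=\exp(-c_0\min\{L,L^2/t\})$, with $c_0$ a small constant.

\begin{lemma}\label{L.Strip}
For $x,y\in[0,L]$ and $t\ge0$:
\begin{enumerate}
\item[(a)] $h_t(y):=\int h(x)\,p_t(y,dx)\le Ce^{Ct/L^3}h(y)$.
\item[(b)] $p_t(y,[x,x+1])\le Ce^{Ct/L^3}h(x)h(y)\,(1+t\wedge L^2)^{-3/2}$.
\item[(c)] $p_t(y,[x,x+1])\le Ce^{Ct/L^3}h(x)h(y)\,L^{-3}\Delta_t$ if $|x-y|\ge L/4$.
\item[(d)] There is a constant $C_0$ such that, with $x_0=L-C_0$ and for $t\ge2L^2$,
$$\sum_{t\le s<t+L^2}p_s(x_0,[x_0,L])\ge cL^{-1}e^{-Ct/L^3}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $t\le L^2$. Then $\eps t$ is bounded, so the drift only moves the barriers by a constant, and (a) follows from the third fact. For (b), cut the walk into three nearly equal pieces, as in \cite[Appendix]{AS}. The first piece survives with probability at most $Ch(y)/\sqrt t$. The last piece, read backwards from its endpoint, survives with probability at most $Ch(x)/\sqrt t$. Given both, the middle piece has the required sum with probability at most $C/\sqrt t$.

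In case (c), one of the three pieces has displacement at least $L/15$. We claim that this costs an additional factor $C\exp(-c\min\{L,L^2/t\})$, which proves (c) if $c_0$ is small. For the middle piece, apply Chernoff's bound to one of its halves and the first fact to the other. For an outer piece starting at distance at least $L/100$ from the barriers, Chernoff's bound suffices. An outer piece starting closer must first reach distance $L/50$, which has probability at most $Ch(y)/L$ or $Ch(x)/L$. Unless it makes a jump larger than $L/100$, it must then move a further $L/50$, and Chernoff's bound applies again.

Now let $t\ge L^2$. Applying (b) to the last $L^2$ steps gives
\begin{equation}\label{eq:last}
p_t(y,[x,x+1])\le CL^{-3}h(x)\,h_{t-L^2}(y).
\end{equation}
By \eqref{eq:root}, $e^\eps E[e^{i\pi(Y_1+\eps)/L}]=1+O(L^{-3})$. Taking account of the killing, we get
$$|h_1(x)-h(x)|\le CL^{-2}+Ce^{-c\min\{x,L-x\}}.$$
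Integrating this against \eqref{eq:last} yields
\begin{equation}\label{eq:slow}
|h_{t+1}(y)-h_t(y)|\le CL^{-3}h_{t-L^2}(y).
\end{equation}
This proves (a) for all $t$. Then (b) and (c) for $t\ge L^2$ follow from \eqref{eq:last}.

For (d), let $C_0>\eps L^2$ and $y=x_0$. We have $h_t\le C$ for $t\le L^2$. Convergence to the meander shows that $p_{L^2}(x_0,[L/3,2L/3])\ge c/L$, so $h_{L^2}\ge c$. Induction with \eqref{eq:slow} now gives
$$h_{t-L^2}\le2h_t\quad\text{and}\quad h_t\ge ce^{-Ct/L^3},\qquad t\ge2L^2 .$$
By \eqref{eq:last}, the points within $\alpha L$ of the barriers contribute at most $C\alpha^3h_t$ to $h_t$, with $C$ independent of $C_0$. Fixing $\alpha$ small, we obtain $p_t(x_0,[\alpha L,(1-\alpha)L])\ge ch_t/L$. From any point of this interval, the walk enters $[x_0,L]$ in fewer than $L^2$ steps, without being killed, with probability at least $c$. This follows from Donsker's theorem and the bound on overshoots, provided $C_0$ is large. This proves (d).
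\end{proof}

Let $k\ge1$, and let $\mathcal J\subset[2L^2,4kL^3]$ be an interval of at least $L^3/2$ integers. Call a particle \emph{successful} if its generation is in $\mathcal J$ and its height is in $[x_0,L]$. Let $\varphi_t(x)$ be the probability that a particle of generation $t$ at height $x$ is successful or has a successful descendant.

\begin{lemma}\label{L.Success}
We have $\varphi_t(x)\le e^{Ck}h(x)e^{x-L}$ and $\varphi_0(x_0)\ge e^{-Ck}$.
\end{lemma}

\begin{proof}
Let $U_t(x)$ be the expected number of successful particles among the given particle and its descendants. Since $\sum_{s\le4kL^3}(1+s\wedge L^2)^{-3/2}\le Ck$, Lemma~\ref{L.Strip}(b) gives $U_t(x)\le e^{Ck}h(x)e^{x-L}$, which proves the first claim. It also gives
\begin{equation}\label{eq:green}
\sum_{r\le4kL^3}\int h(y)^2e^{y-L}\,p_r(x_0,dy)\le e^{Ck}.
\end{equation}

Let $N$ be the number of successful particles when the process starts from $x_0$. Applying Lemma~\ref{L.Strip}(d) to $\lfloor L/2\rfloor$ disjoint subintervals of $\mathcal J$ gives $E[N]\ge e^{-Ck}$. Classifying pairs of successful particles by their last common ancestor gives
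$$E[N^2]\le3\sum_{r\le4kL^3}\int U_r(y)^2e^{x_0-y}\,p_r(x_0,dy)\le e^{Ck},$$
by \eqref{eq:green}. Hence $P(N>0)\ge E[N]^2/E[N^2]\ge e^{-Ck}$.
\end{proof}

\subsection{The lower bound}

Consider the pairs of paths of length $r+s$ from $v$ whose common initial segment has exactly $r$ edges. The fraction of them that meet again for the first time at time $r+s$ is $q_v(r,s)=\sum_wQ^r(v,w)q_w(s)$. By Assumption [G] this is at most $C_G/n$ when $s>\tau$. Define
$$\bar q_s=\begin{cases}e^{\ell^{1/4}}/n,&s\le\tau,\\C_G/n,&s>\tau,\end{cases}$$
and call $v$ \emph{good} if $q_v(r,s)\le\bar q_s$ for all $r\le\ell^4$ and $s\ge1$. Since $Q$ is doubly stochastic, Markov's inequality shows that the fraction of bad vertices is at most $\ell^Ce^{-\ell^{1/4}}$. A bound of the same form holds for the probability that a uniform path of length at least $\tau$, from any vertex, ends at a bad vertex. Set $T=\lceil\ell^3\rceil$ and $k_*=\lceil10\log\ell\rceil$.

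\begin{lemma}\label{L.Block}
Let $n$ be large, $v$ good and $1\le k\le k_*$. With probability at least $1-e^{-k}$ there is a path $\bp$ from $v$ to a good vertex such that
$$kT\le|\bp|<(k+1)T\qquad\text{and}\qquad S(\bp)\ge-\eps(\ell)|\bp|-Ck^2 .$$
\end{lemma}

\begin{proof}
Let $C_1$ and $C_2$ be large integers, chosen in this order. Put
$$r_0=C_1k,\qquad m=d^{r_0},\qquad L=\lfloor\ell\rfloor-C_2k,\qquad\mathcal J=[kT-r_0,(k+1)T-r_0).$$
For large $n$, the constants in the factors $e^{Ck}$ below do not depend on $C_1$ or $C_2$. Both $m$ and $e^{Ck}$ are bounded by powers of $\ell$.

\emph{The process on the graph.} The number of first meetings among the $m$ paths of length $r_0$ from $v$ is at most $m^2r_0^2\bar q_1<1$. So these paths end at distinct vertices. By Chernoff's bound and a union bound, they all have $S\ge-Cr_0$, except with probability $e^{-k}/4$.

Place a particle of height $x_0$ at each of the $m$ endpoints, and call this generation $0$. From then on, a particle sends one child along each of the $d$ edges that extend its path, and the child's increment is the variable on that edge plus $\eps(L)$. Children outside $[0,L]$ are killed. If several children of generation $t$ arrive at the same vertex, keep one with the largest value of $\varphi_t$ and delete the others. Stop when a successful particle appears. The living particles are always at distinct vertices, so they use distinct edges and reproduce independently.

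Consider the product of $1-\varphi_t(x)$ over the living particles. Reproduction preserves its conditional mean, and deleting a particle at height $x$ increases it by at most $\varphi_t(x)$. Its final value is the indicator that there is no success. Therefore
\begin{equation}\label{eq:fail}
P(\text{no success})\le(1-\varphi_0(x_0))^m+\mathcal E,
\end{equation}
where $\mathcal E$ is the expected sum of $\varphi_t(x)\wedge\varphi_t(x')$ over all colliding pairs of children.

\emph{The cost of collisions.} The paths of two colliding children meet for the first time since they separated. The increments along such a pair of paths have the same joint law as on the tree. We may therefore bound $\mathcal E$ by summing over pairs in the strip process, without deletions, and multiplying by the fraction of pairs of paths that meet.

By Lemma~\ref{L.Success}, the expected sum of $\varphi\wedge\varphi$ over the pairs that separated $s$ steps earlier, at a given particle of height $y$, is at most
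$$\Xi_s(y)=e^{Ck}e^{2y-L}\iint_{x'\le x}e^{-x}h(x')\,p_s(y,dx)\,p_s(y,dx').$$
By Lemma~\ref{L.Strip}(a), the contribution from $y\le L/2$ or $x\ge L/4$ is at most $e^{Ck}L^2e^{y-L/4}$. In the remaining case Lemma~\ref{L.Strip}(c) applies to both kernels. Since $\sum_xe^{-x}h(x)\sum_{x'\le x}h(x')^2\le C$, that contribution is at most $e^{Ck}e^{2y-L}h(y)^2L^{-6}\Delta_s$. For $s\le\tau$ we have $\Delta_s\le e^{-c\sqrt\ell}$, so $\bar q_s\Delta_s\le C/n$ for every $s$. Hence
\begin{equation}\label{eq:pair}
\bar q_s\,\Xi_s(y)\le\frac{e^{Ck}}n\Big(e^{2y-L}h(y)^2L^{-6}+e^{y-L/5}\Big).
\end{equation}

A pair descends either from two different initial particles or from the same one. Since $\bar q_s$ is nonincreasing,
$$\mathcal E\le\sum_{s\le4kL^3}\bar q_s\Big(m^2\,\Xi_s(x_0)+m\sum_{r\le4kL^3}\int\Xi_s(y)\,e^{x_0-y}\,p_r(x_0,dy)\Big).$$
Now \eqref{eq:pair}, \eqref{eq:green} and Lemma~\ref{L.Strip}(a) give
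$$\mathcal E\le m^2e^{Ck}\,\frac{L^3}n\Big(\frac{e^L}{L^6}+L^3e^{4L/5}\Big)\le m^2e^{Ck}e^{L-\ell}.$$
This is the step that fixes the coefficient $3$ in the definition of $\ell$.

\emph{Conclusion.} The first term in \eqref{eq:fail} is at most $\exp(-me^{-Ck})$. Choose $C_1$ so that this is at most $e^{-k}/4$, and then $C_2$ so that $\mathcal E\le e^{-k}/4$. If deletions are ignored, all paths of a given length have the same probability of being successful. So the expected number of successful particles at bad vertices is at most $me^{Ck}\ell^Ce^{-\ell^{1/4}}\le e^{-k}/4$. Outside these four events, a successful particle gives a path to a good vertex with
$$S(\bp)\ge-Cr_0-\eps(L)|\bp|\ge-\eps(\ell)|\bp|-Ck^2,$$
because $\eps(L)-\eps(\ell)=O(k\ell^{-3})$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{T.Main}]
Start at a good vertex. Wait for the first time at which a path as in Lemma~\ref{L.Block} exists for some $k\le k_*$, and follow that path. If there is none, follow a path of length $(k_*+1)T$ to a good vertex, chosen without looking at the weights. The length of the resulting path $\bp$ is a stopping time and is at least $T$. By Lemma~\ref{L.Block} and the Cauchy--Schwarz inequality,
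$$E\big[(S(\bp)+\eps(\ell)|\bp|)^-\big]\le\sum_{k\ge1}Ck^2e^{-(k-1)}+C\ell^4e^{-k_*/2}\le C .$$
Repeat the construction from the endpoint. For fixed $n$, the successive losses have conditional means at most $C$ and bounded conditional second moments. By the strong law for martingales, the concatenation of the first $j$ paths satisfies
$$\liminf_{j\to\infty}\frac{S(\bp)}{|\bp|}\ge-\eps(\ell)-\frac CT\qquad\text{a.s.}$$
With \eqref{eq:norms}, this gives $\theta(\gamma_n-\gamma)\ge-\eps(\ell)-C\ell^{-3}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C.Models}]
\emph{Redrawn graph.} Lemma~\ref{L.Comp} uses only that each of the $n$ vertices has $d$ inbound edges at each time, so the upper bound is unchanged. For the lower bound, average also over the edges, which are independent of the weights. Two separated paths first meet at a given time with probability at most $1/n$, so every vertex may be declared good. The $m$ initial paths end at distinct vertices except with probability $m^2r_0/n=o(e^{-k})$. The rest of the proof is the same.

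\emph{Selection.} Lemma~\ref{L.Comp} holds with $z_w(t)$ equal to the weight of the $w$th retained particle. The use of Jensen's inequality is replaced by the observation that deleting children decreases the sum. This gives the upper bound. For the lower bound, take the paths from one vertex in the redrawn graph and keep only the best path ending at each vertex. This is a system of at most $n$ particles with the same reproduction law. Coupling the displacements by rank shows that it is dominated by the system that keeps the $n$ rightmost children.

\emph{Complex weights.} Condition on the moduli, and choose $\beta$ with $\beta\theta\le2$. The mean of the squared Hilbert--Schmidt norm of the matrix product is the sum of the squared moduli of the path weights. Jensen's inequality and the bound on $E[\log y_t]$ then give the upper bound. Each row sum of the product is a polynomial that is affine in each phase, with one monomial for each path. Apply the identity $\frac1{2\pi}\int_0^{2\pi}\log|b_0+b_1e^{it}|\,dt=\log(|b_0|\vee|b_1|)$ to one phase at a time. It shows that the mean logarithm of the modulus of this polynomial is at least the logarithm of its largest coefficient. So the Lyapunov exponent is at least the growth rate of the recursion with maxima.
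\end{proof}

\subsection{The stationary distribution}

\begin{proof}[Proof of Theorem~\ref{T.Stat}]
By backward iteration, we may take
$$R_v=\bigoplus_{\bp\text{ from }v}\zeta_{\bp}\,e^{\delta_n|\bp|+S(\bp)/\theta},$$
where $\zeta_\bp$ is the vertex noise at the endpoint of $\bp$ at time $|\bp|$. Let $R_v^{<k}$ be the contribution of the paths of length less than $k$. By Assumption [G] and regularity, with probability tending to one no two distinct paths of equal length at most $k$ from $I_1,\dots,I_m$ have the same endpoint. So for fixed $k$ the variables $R^{<k}_{I_j}$ converge to independent copies of the depth-$k$ truncation of $\cR^*_\delta$.

\emph{Part (A).} Use Lemmas~\ref{L.Cap} and~\ref{L.Comp} with $B=2\log\log\ell$, $L=\ell+2B$ and starting vertex $I$. Then $n\rho\le Ce^{-B}\ell^{-3}$. Put $\eta=\beta(\eps(L)-\theta\delta_n)$. Theorem~\ref{T.Main} gives $\eps(L)=\theta\delta_n^*+O(B\ell^{-3})$, so the hypothesis implies $\eta\ell^3\to\infty$. As in \eqref{eq:norms}, the paths of length at least $k$ contribute at most $C(\sum_{t\ge k}e^{-\eta t}y_t)^{1/(\beta\theta)}$ to $R_I$. It remains to show that this tends to zero in probability as $n\to\infty$ and then $k\to\infty$.

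For $t\le T$, take $F(x)=1\wedge x$ in Lemma~\ref{L.Comp}. Since $Tn\rho\to0$ and $u(x)\le Ce^{x\vee(-B)}$,
\begin{equation}\label{eq:short}
\limsup_{n\to\infty}E\Big[1\wedge\sum_{t=k}^Ty_t\Big]\le E[1\wedge CM_k],
\end{equation}
where $M_k$ is the sum of $e^S$ over generation $k$ of the tree. This martingale tends to zero almost surely because $dE[Xe^X]=0$ \cite{Big77}. Applied to finite ranges of $t$, the bound \eqref{eq:short} also shows that $\cR_0^*$ is finite.

For $t>T$, let $t_j=2^jT$ and $\Sigma_j=\sum_{s\le t_j}y_s$. We claim that, with probability tending to one,
\begin{equation}\label{eq:long}
\log\Sigma_j\le\eta t_j/4\qquad\text{for all }j\ge1 .
\end{equation}
This completes the proof of (A), since it implies $\sum_{t>T}e^{-\eta t}y_t\le\sum_{j\ge1}e^{-\eta t_j/4}\to0$.

When $t_j\le\ell^4$, take $F(x)=\log(1+x)\wedge(\eta t_j/4)$. Lemma~\ref{L.Cap} gives $P(W>e^{\beta x})\le Ce^{-(x\wedge B)}$ for $x\ge0$, so $E[F(W)]\le C+Ce^{-B}\eta t_j$. By Lemma~\ref{L.Comp} and Markov's inequality,
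$$P(\log\Sigma_j>\eta t_j/4)\le\frac C{\eta t_j}+Ce^{-B}.$$
There are $O(\log\ell)$ such values of $j$ and $e^{-B}=(\log\ell)^{-2}$, so the sum of these bounds tends to zero.

For larger $j$, divide time into blocks of length $T_1=\lfloor\ell^4\rfloor$. Let $D_i$ be the logarithm of the total weight of the paths of length at most $T_1$, from all vertices, that start at the beginning of block $i$. The $D_i$ are i.i.d.\ and nonnegative. Lemma~\ref{L.Comp} gives $E[D_i]\le\log(1+nH)+T_1n\rho\le C\ell$. Moreover $\log\Sigma_j\le\sum_{i\le\lceil t_j/T_1\rceil}D_i$. By the maximal inequality for averages,
$$P\Big(\sup_{r\ge1}\frac1r\sum_{i\le r}D_i>\frac{\eta T_1}8\Big)\le\frac{C\ell}{\eta T_1}\to0 .$$
This proves \eqref{eq:long}.

\emph{Part (B).} Here $\theta\delta_n\ge\eps(\ell)-C\ell^{-3}$ and $\delta_n\to0$. Apply Lemma~\ref{L.Block} with $k=1$. For large $n$, with probability at least $1/2$, some path from $I$ of length at least $T$ contributes at least a constant $c_1>0$ to $R_I$. Let $F(x)=x/(1+x)$, and choose $A$ with $P(\cR_0^*\ge A)\le1/4$. For every fixed $k$,
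$$\liminf_{n\to\infty}E\big[F(R_I)-F(R_I^{<k})\big]\ge\tfrac14\big(F(A+c_1)-F(A)\big)>0 .$$
Letting $k\to\infty$ gives $\liminf_nE[F(R_I)]>E[F(\cR_0^*)]$.
\end{proof}

\section*{Appendix}

We verify Assumption [G] for two models of random regular digraphs. In the \emph{directed configuration model}, each vertex has $d$ inbound and $d$ outbound half-edges, and the two sets of half-edges are matched uniformly. In the \emph{permutation model}, the edges are given by $d$ independent uniform permutations of $V_n$.

For the first condition, it suffices that for some fixed $j$ the norm of $Q^j$ on vectors with zero sum is at most $1-c$. Indeed, we then have $|Q^\tau(v,w)-1/n|\le(1-c)^{\lfloor\tau/j\rfloor}\le1/n$. In the configuration model with $d\ge3$, the singular values of $dQ$ are the nonnegative eigenvalues of a random bipartite $d$-regular graph. The second of these is at most $2\sqrt{d-1}+o(1)$ with high probability \cite{BDH}, so $j=1$ works. In the permutation model, the norm in question converges in probability to the norm of the same polynomial in the regular representation of the free group \cite{BC}. By Haagerup's inequality that norm is at most $(j+1)d^{-j/2}$, which is less than one for large $j$.

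For the second condition, reveal the edges used by the two paths one at a time. The paths cannot meet within $\tau$ steps unless a newly revealed edge leads to a vertex already visited. In both models this has probability at most $C\tau^2/n$. By Markov's inequality, $n^{-1}\sum_v\sum_{s\le\tau}q_v(s)\le(\log n)^4/n$ with probability tending to one.

\end{document}
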